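\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{announce}[2]{\par\medskip\noindent\textbf{#1 \ref{#2}.}\ \itshape}{\par\medskip}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Rh}{\widehat{\mathcal{R}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Stab}{\mathrm{Stab}}

\title{Residual finiteness of Artin groups of large type\\ and of type FC, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that all Artin groups of large type and all Artin groups of type FC are residually finite. It follows that these groups are Hopfian and have residually finite automorphism groups. We also show that the corresponding pure Artin groups are residually $p$-finite for every prime $p$, and therefore bi-orderable.
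\end{abstract}

\section{Introduction}

Let $S$ be a finite set, and let $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ be given for all distinct $s,t\in S$. The associated \textit{Artin group} is:
\[
A=\langle\ \sigma_s\ (s\in S)\ \mid\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\ \ (m_{st}<\infty)\ \rangle .
\]
Adding the relations $\sigma_s^2=1$ gives the \textit{Coxeter group} $W$, in which the image of $\sigma_s$ is denoted by $s$. The kernel $P$ of the projection $\theta:A\to W$ is the \textit{pure Artin group}. For $J\subset S$, we denote by $A_J$ and $W_J$ the subgroups generated by the generators indexed by $J$, and we set $P_J=P\cap A_J$.

A subset $T$ of $S$ is \textit{spherical} if $W_T$ is finite, and is a \textit{clique} if $m_{st}<\infty$ for all distinct $s,t\in T$. The group $A$ is of \textit{spherical type} if $S$ is spherical, of \textit{type FC} if every clique is spherical, and of \textit{large type} if $m_{st}\geq 3$ for all $s\neq t$. It is \textit{right-angled} if all the $m_{st}$ lie in $\{2,\infty\}$. Type FC includes both the right-angled groups and the groups of spherical type.

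\medskip

Let $p$ be a prime. A group is \textit{residually finite} (resp.\ \textit{residually $p$-finite}) if each non-trivial element survives in some finite quotient (resp.\ finite $p$-quotient). A subset of a group is \textit{separable} if it is closed in the profinite topology.

The finite quotients of right-angled Artin groups are well understood. These groups are residually torsion-free nilpotent \cite{DK}, hereditarily conjugacy separable \cite{M2}, and, by a theorem of Toinet, hereditarily conjugacy $p$-separable \cite{To}. For general Artin groups, even residual finiteness is a long-standing question. It holds in spherical type, because these groups are linear \cite{CW,Di}, and for the affine groups on three generators \cite{Sq}. Blasco-Garc\'ia, Mart\'inez-P\'erez and Paris proved it in type FC when all finite labels are even \cite{BMP}. Blasco-Garc\'ia, Juh\'asz and Paris proved it for further families, among them the groups whose finite labels form a forest \cite{BJP}. Jankiewicz proved it for most three-generator groups with labels at least $4$, and for certain groups on more generators \cite{J}. Goldman proved it when the graph of finite labels has no triangle and no square with all labels $2$ \cite{Go}. To our knowledge, the question was open both for large type and for type FC. We settle these two cases:

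\begin{announce}{Theorem}{main}
Every Artin group of large type, and every Artin group of type FC, is residually finite.
\end{announce}

Combined with classical results of Mal'cev and Baumslag, this gives a first application. The Hopf property had been obtained for many groups of large type by Mangioni and Sisto \cite{MS}.

\begin{announce}{Corollary}{hopf}
An Artin group of large type or of type FC is Hopfian, and its automorphism group is residually finite.
\end{announce}

The next application concerns the pure Artin group, which is not finitely generated when $W$ is infinite. It extends results of Falk and Randell for pure braid groups \cite{FR}, and of Marin for spherical type \cite{Ma1,Ma2}. Marin's result is used in the proof.

\begin{announce}{Theorem}{pure}
Suppose that every irreducible component of every clique is spherical or of large type. Then $P$ is residually $p$-finite for every prime $p$.
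\end{announce}

\begin{announce}{Corollary}{order}
Under the same assumption, $P$ is bi-orderable, and $A$ has a locally indicable, hence left-orderable, subgroup of finite index.
\end{announce}

In both cases, the proof of Theorem \ref{main} has two parts. We first show that the Zassenhaus filtration of $P$ has trivial intersection. Here we follow the pattern of \cite{M2} and \cite{To}, an induction through amalgams and HNN extensions. In large type, however, we add one wall of $W$ at a time, rather than one generator of $A$. We then have to produce $p$-quotients of $P$ which are periodic under a finite index subgroup of $W$. In type FC we climb the filtration one step at a time, using special cube complexes. In large type we solve the obstruction equations directly, on the profinite completion of the set of walls.

The method does not reach all Artin groups. For example, it says nothing about the three-generator group with labels $(2,3,7)$, for which Lemma \ref{triangle} fails.

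\medskip

Section 2 collects facts on Artin groups and their retractions, and Section 3 contains a lemma on HNN extensions. Type FC is treated in Section 4. In Section 5 we study convex sets of chambers in large type, and in Section 6 we complete the proof of Theorem \ref{main}. The applications are in Section 7. A prime $p$ is fixed throughout.

\section{Artin groups and retractions}

We refer to \cite{Da} for Coxeter groups. The group $W$ acts faithfully on the real vector space with basis $(\alpha_s)_{s\in S}$. It preserves the form given by $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=-2\cos(\pi/m_{st})$. The matrix entries lie in the ring of integers $\mathcal{O}$ of a number field, so reduction modulo $N\mathcal{O}$ gives a finite quotient of $W$ for each $N\geq 1$.

Let $U$ be the interior of the Tits cone. It is an open convex subset of the dual space. Each reflection fixes a \textit{wall}, the zero set in $U$ of a pair of opposite roots. We denote by $\R$ the set of walls, and by $r_H$ the reflection in the wall $H$. The walls form a locally finite family, and cut $U$ into chambers, which we identify with the elements of $W$. A \textit{parabolic subgroup} of $W$ is a conjugate of some $W_J$. An intersection of parabolic subgroups is parabolic, and the stabilizer of a point of $U$ is a finite parabolic subgroup.

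A \textit{polygon} is a coset $wW_{\{s,t\}}$ with $m=m_{st}<\infty$. It is a cycle of length $2m$ in the Cayley graph of $W$, and its edges cross $m$ walls, called its \textit{walls}.

\medskip

Let $X$ be the covering of the presentation $2$-complex of $A$ with fundamental group $P$. Its vertex set is $W$, and there is an edge labelled $\sigma_s$ from $w$ to $ws$ for all $w$ and $s$. The loop $\sigma_s^2$ at $w$ is a \textit{meridian} of the wall separating $w$ from $ws$. For $H\in\R$, let $\ell_H:P\to\Z$ send a loop to half the signed number of its edges that cross $H$. The meridians of $H$ all have the same homology class $x_H$, and $(x_H)_{H\in\R}$ is a basis of $H_1(P,\Z)$, permuted by $W$ (see \cite{Ti}).

For $\Omega\subset W$, let $X_\Omega$ be the union of the cells whose vertices all lie in $\Omega$. When $X_\Omega$ is connected, we set $P(\Omega)=\pi_1(X_\Omega)$. By \cite{L}, $A_J$ is the Artin group on $J$, so that $P(W_J)=P_J$.

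\begin{lemma}\label{retraction}
Let $J\subset S$. The nearest point projection $W\to W_J$ extends to a $W_J$-equivariant retraction $\rho_J:X\to X_{W_J}$. It sends an edge crossing a wall of $W_J$ to an edge crossing the same wall, preserving orientations, and it collapses all other edges. It maps $W_{J'}$ onto $W_{J\cap J'}$ for every $J'\subset S$.
\end{lemma}

\begin{proof}
See \cite{GP}, Theorem 2.2, and its proof.
\end{proof}

For a group $G$, let $I_G$ be the augmentation ideal of $\F[G]$. The \textit{Zassenhaus filtration} is given by $D_k(G)=\{g\in G\mid g-1\in I_G^k\}$. We use the following facts (see \cite{DDMS}, Chapters 11 and 12). A surjective homomorphism maps $D_k$ onto $D_k$. The sum $\gr\, G$ of the groups $\gr_kG=D_k(G)/D_{k+1}(G)$ is a restricted Lie algebra, generated by $\gr_1G=H_1(G,\F)$. If $G$ is finitely generated, then the groups $G/D_k(G)$ are finite $p$-groups, and every finite $p$-quotient of $G$ factors through one of them.

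By Lemma \ref{retraction}, $P_J$ is a retract of $P$. Hence:
\begin{equation}\label{strict}
A_J\cap D_k(P)=D_k(P_J).
\end{equation}

\begin{lemma}\label{cosets}
Fix $k\geq1$, and let $\overline{A}_J$ be the image of $A_J$ in $A/D_k(P)$. For all $J,J',J''\subset S$, we have:
\[
\overline{A}_J\overline{A}_{J'}\cap\overline{A}_{J''}=\overline{A}_{J\cap J''}\overline{A}_{J'\cap J''}.
\]
In particular, $\overline{A}_J\cap\overline{A}_{J''}=\overline{A}_{J\cap J''}$.
\end{lemma}

\begin{proof}
Suppose that $ab=dc$, with $a\in A_J$, $b\in A_{J'}$, $c\in A_{J''}$ and $d\in D_k(P)$. Read both sides as paths in $X$ starting at $1$. The left side is a path in $X_{W_J}$ followed by a path in $X_{\theta(c)W_{J'}}$. Applying $\rho_{J''}$, we get $a'b'=\rho_{J''}(d)c$, with $a'\in A_{J\cap J''}$ and $b'\in A_{J'\cap J''}$. Since $\rho_{J''}(d)\in D_k(P)$, the non-trivial inclusion follows.
\end{proof}

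\begin{theorem}[Marin]\label{marin}
If $A$ is of spherical type, then $P$ is residually $p$-finite.
\end{theorem}

\begin{proof}
The group $P$ is finitely generated, and residually torsion-free nilpotent by \cite{Ma1,Ma2}. Now apply \cite{Gr}, Theorem 2.1.
\end{proof}

We shall also use that an extension of a free group by a finite $p$-group is residually $p$-finite (\cite{Gr}, Lemma 1.5).

\begin{proposition}\label{cliques}
If $P_T$ is residually $p$-finite for every clique $T$, then so is $P$.
\end{proposition}

\begin{proof}
We first recall why an amalgam $G=G_1\ast_CG_2$ of residually $p$-finite groups along a common retract is residually $p$-finite (compare \cite{BE}). Write $G_i=M_i\rtimes C$, so that $G=(M_1\ast M_2)\rtimes C$. It suffices to treat $g\neq1$ in $M_1\ast M_2$. Choose normal subgroups $N_i$ of $p$-power index in $G_i$ containing no syllable of $g$. Set $\overline{M}_i=M_i/(M_i\cap N_i)$ and $\overline{C}=C/(C\cap N_1\cap N_2)$. Then $g$ survives in $(\overline{M}_1\ast\overline{M}_2)\rtimes\overline{C}$, which is an extension of a free group by a finite $p$-group.

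Now we argue by induction on $|S|$. If $m_{st}=\infty$, then $A$ is the amalgam of $A_{S\setminus s}$ and $A_{S\setminus t}$ along $A_{S\setminus\{s,t\}}$, and similarly for $W$. The quotient by $P$ of the Bass-Serre tree of $A$ is the Bass-Serre tree of $W$. So $P$ is the fundamental group of a tree of residually $p$-finite groups. By Lemma \ref{retraction}, each edge group is a retract of $P$. The group of a finite subtree is therefore residually $p$-finite, by the first paragraph. It is also a retract of $P$: retract each remaining branch onto the edge group along which it is attached. Every element of $P$ lies in the group of some finite subtree, and the result follows.
\end{proof}

\section{HNN extensions}

\begin{definition}
Let $E<G$ be finitely generated groups. We say that $E$ is tight in $G$ if $E\cap D_k(G)=D_k(E)$ for all $k$, and $\bigcap_kED_k(G)=E$.
\end{definition}

Tightness is transitive. The trivial subgroup is tight in $G$ if and only if $G$ is residually $p$-finite. The next lemma is in the spirit of Higman's work on amalgams of $p$-groups \cite{Hi}.

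\begin{lemma}\label{hnn}
Let $E$ be tight in $G$, and let $\varphi$ be an automorphism of $E$ acting trivially on $H_1(E,\F)$. Then $G$ is tight in:
\[
G^*=\langle\ G,\ t\ \mid\ tet^{-1}=\varphi(e),\ \forall e\in E\ \rangle .
\]
\end{lemma}

\begin{proof}
Fix $k$, and set $\overline{G}=G/D_k(G)$ and $\overline{E}=E/D_k(E)$. Then $\overline{E}<\overline{G}$, and $\gr\,\overline{E}$ embeds in $\gr\,\overline{G}$. Choose elements $g_i\in D_{d_i}(\overline{G})$ lifting a homogeneous basis of $\gr\,\overline{G}$, beginning with elements of $\overline{E}$ that lift a basis of $\gr\,\overline{E}$. By Jennings' theorem, the ordered products $\prod_i(g_i-1)^{a_i}$, with $0\leq a_i<p$ and $\sum a_id_i\geq n$, form a basis of $I_{\overline{G}}^n$. Hence $\F[\overline{G}]$ is a free left $\F[\overline{E}]$-module on elements $b_j$, of weights $w_j$, and:
\[
I_{\overline{G}}^n=\bigoplus_jI_{\overline{E}}^{\,\max(n-w_j,0)}\,b_j\qquad(n\geq0).
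\]

Define $\tau(\sum c_jb_j)=\sum\varphi(c_j)b_j$, for $c_j\in\F[\overline{E}]$. Let $G$ act on $\F[\overline{G}]$ by left multiplication, and let $t$ act by $\tau$. This defines an action of $G^*$. The assumption on $\varphi$ gives $(\varphi-1)I_{\overline{E}}^n\subset I_{\overline{E}}^{n+1}$, and so $I_{G^*}$ maps $I_{\overline{G}}^n$ into $I_{\overline{G}}^{n+1}$, for all $n\geq 0$. If $g\in G\cap D_k(G^*)$, then $(g-1)\cdot1\in I_{\overline{G}}^k$, whence $g\in D_k(G)$. This is the first condition.

The action factors through the HNN extension $\overline{G}^*$ of $\overline{G}$ along $\varphi:\overline{E}\to\overline{E}$. Its image is a finite $p$-group in which $\overline{G}$ embeds. So $\overline{G}^*$ is an extension of a free group by a finite $p$-group, and is residually $p$-finite. Let $g\in G^*\setminus G$. Since $\bigcap_kED_k(G)=E$, a reduced form of $g$ remains reduced in $\overline{G}^*$ when $k$ is large. By Britton's Lemma, the image of $g$ then lies outside the finite subgroup $\overline{G}$, and this remains true in some finite $p$-quotient of $\overline{G}^*$. This is the second condition.
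\end{proof}

\section{Artin groups of type FC are residually finite}

In this section, $A$ is of type FC. For $k\geq1$, let $G^{(k)}$ be the quotient of $A$ by the normal closure of the groups $D_k(P_T)$, with $T$ spherical. Thus $G^{(1)}=W$, and $G^{(k)}$ maps onto $A/D_k(P)$. By Theorem \ref{marin} and Proposition \ref{cliques}, we have $\bigcap_kD_k(P)=\{1\}$. So it is enough to prove that each $G^{(k)}$ is residually finite. We shall prove that it is virtually compact special, in the sense of Haglund and Wise \cite{HW1}.

Recall that a group $G$ is \textit{good} if $H^*(\widehat{G},M)\to H^*(G,M)$ is bijective for every finite $G$-module $M$. If $G$ is finitely generated, residually finite and good, then every group mapping onto $G$ with finite kernel is residually finite (see \cite{Se}, I.2.6, and \cite{GJZ}).

\begin{theorem}\label{special}
Let $G$ act properly and cocompactly on a CAT(0) cube complex. Suppose that a finite index subgroup acts freely, with special quotient. Then $G$ is residually finite and good. If $L,L'<G$ each act cocompactly on a convex subcomplex, then $LL'$ is separable in $G$.
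\end{theorem}

\begin{proof}
See \cite{HW1} for residual finiteness, \cite{MZ} for goodness, and the appendix of \cite{Re} for the last assertion.
\end{proof}

Fix $k$, and write $G=G^{(k)}$. For $J\subset S$, let $G_J$ be the image of $A_J$ in $G$. If $T$ is spherical, then $G_T$ is the finite group $A_T/D_k(P_T)=\overline{A}_T$, by (\ref{strict}). For $s\in S$, we set $L_s=G_{\mathrm{lk}(s)}$, where $\mathrm{lk}(s)=\{t\neq s\mid m_{st}<\infty\}$.

Following Charney and Davis \cite{CD}, let $Y$ be the cube complex whose vertices are the cosets $gG_T$, with $T$ spherical, and whose cubes are the intervals $[gG_T,gG_{T'}]$, with $T\subset T'$. The edge from $gG_T$ to $gG_{T\cup s}$ is oriented in this direction, and is labelled $s$. The group $G$ acts properly and cocompactly on $Y$, preserving labels and orientations.

\begin{lemma}
The complex $Y$ is CAT(0).
\end{lemma}

\begin{proof}
Since $G$ is the direct limit of the groups $G_T$, the complex $Y$ is simply connected (\cite{BH}, II.12). It remains to check that links are flag. The link of the vertex $G_T$ is the join of its outgoing and incoming parts. The outgoing part is flag because cliques are spherical. By Lemma \ref{cosets}, the incoming part is the nerve of the family of cosets $gG_{T\setminus s}$, with $g\in G_T$ and $s\in T$. We show by induction on $|T|$ that pairwise intersecting cosets of this kind have a common point.

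Consider three of them, $C$, $C'$, $C''$, of types $J$, $J'$, $J''$. Choose $x\in C\cap C''$ and $z\in C'\cap C''$. Then $x^{-1}z\in G_JG_{J'}\cap G_{J''}$. By Lemma \ref{cosets}, $x^{-1}z=ab$ with $a\in G_{J\cap J''}$ and $b\in G_{J'\cap J''}$, and so $xa\in C\cap C'\cap C''$. Thus, given a pairwise intersecting family, the traces on one member of the other members still intersect pairwise. The induction hypothesis applies to these traces.
\end{proof}

Parallel edges of $Y$ have the same label and orientation. The hyperplanes labelled $s$ correspond to the cosets of $L_s$, the edge from $gG_T$ to $gG_{T\cup s}$ being dual to $gL_s$. The group $L_s$ acts cocompactly on the carrier of its hyperplane. If the hyperplanes $gL_s$ and $hL_t$ cross, then $m_{st}<\infty$ and $gL_s\cap hL_t\neq\emptyset$. Consider the following condition:

\begin{quote}
$(C_k)$: There is a normal subgroup $\Gamma$ of finite index in $G=G^{(k)}$ such that $G_T\cap\Gamma L_tL_s=G_{T\setminus t}G_{T\setminus s}$, for all spherical $T$ and all $s,t\in T$ (possibly equal).
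\end{quote}

\begin{lemma}\label{criterion}
If $(C_k)$ holds, then $\Gamma$ acts freely on $Y$, and $\Gamma\backslash Y$ is special.
\end{lemma}

\begin{proof}
We have $G_T\cap\Gamma\subset\bigcap_{s\in T}G_{T\setminus s}=\{1\}$, so the action is free. The labels and orientations show that the hyperplanes of $\Gamma\backslash Y$ are two-sided and do not cross themselves. We must exclude direct self-osculation and inter-osculation at a vertex $G_T$.

An incoming edge and an outgoing edge always span a square. Two outgoing edges have distinct labels $s$, $t$. If their hyperplanes cross in $\Gamma\backslash Y$, then $T\cup\{s,t\}$ is a clique, and the edges span a square. Finally, consider incoming edges from $G_{T\setminus t}$ and from $gG_{T\setminus s}$, with $g\in G_T$. If their hyperplanes cross or coincide in $\Gamma\backslash Y$, then $g\in\Gamma L_tL_s$, so $g\in G_{T\setminus t}G_{T\setminus s}$. The two edges then span a square if $s\neq t$, and coincide if $s=t$.
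\end{proof}

\begin{lemma}\label{base}
There is a normal subgroup $W_0$ of finite index in $W$ such that $W_T\cap W_0W_{S\setminus t}W_{S\setminus s}=W_{T\setminus t}W_{T\setminus s}$, for all spherical $T$ and all $s,t\in T$. In particular, $W_T\cap W_0=\{1\}$, and $(C_1)$ holds.
\end{lemma}

\begin{proof}
We may fix $T$, $s$ and $t$. Enlarge $S$ by an element $0$, with $m_{0s}=3$ and $m_{0u}=2$ for $u\neq s$. For a reduced expression $w=u_1\cdots u_l$ in $W$, we have:
\[
w\alpha_0-\alpha_0=\sum_{i\,:\,u_i=s}u_1\cdots u_{i-1}\alpha_s,
\]
which is a sum of positive roots. Let $c(w)\in\mathcal{O}$ be its coefficient on $\alpha_t$. Then $c$ vanishes on $W_{S\setminus t}W_{S\setminus s}$. Conversely, if $w\in W_T$ and $c(w)=0$, then the roots in the sum are roots of $W_{T\setminus t}$. Multiplying $w$ on the left by the corresponding reflections, starting with the last one, deletes all the letters $s$. Hence $w\in W_{T\setminus t}W_{T\setminus s}$. It now suffices to reduce the enlarged representation modulo an integer which divides none of the finitely many non-zero values of $c$ on $W_T$.
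\end{proof}

The group $W$ acts on $\gr\,P$ by conjugation, and $\gr\,P_J$ embeds in $\gr\,P$ by (\ref{strict}). The next lemma provides the periodic quotients that we need.

\begin{lemma}\label{functional}
Let $T$ be spherical, let $s,t\in T$, and let $g\in\gr_kP_T$ lie outside $\gr_kP_{T\setminus t}+\gr_kP_{T\setminus s}$. Let $W_0$ be as in Lemma \ref{base}. There is a $W_0$-invariant linear form $\lambda$ on $\gr_kP$ which vanishes on $\gr_kP_{S\setminus t}+\gr_kP_{S\setminus s}$, but not on $g$.
\end{lemma}

\begin{proof}
Let $F$ be a finite parabolic subgroup of $W$. Translating Lemma \ref{retraction}, we get an endomorphism $e_F$ of $\gr\,P$ which fixes $x_H$ if $r_H\in F$, and kills $x_H$ otherwise. As the $x_H$ generate $\gr\,P$, we have $e_Fe_{F'}=e_{F\cap F'}$ and $we_Fw^{-1}=e_{wFw^{-1}}$. On $\gr_kP$, set:
\[
\varepsilon_F=e_F\prod_{F'\subsetneq F}(1-e_{F'}),
\]
where $F'$ runs over parabolic subgroups. Then $e_F=\sum_{F'\subset F}\varepsilon_{F'}$, as one checks on each joint eigenspace of these commuting idempotents.

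An element $x\in\gr_kP$ lies in the subalgebra generated by the $x_H$ for $H$ in some finite set $\R_x$. If $F'$ is the smallest parabolic subgroup containing $F\cap\{r_H\mid H\in\R_x\}$, then $e_Fx=e_{F'}x$. So $\varepsilon_Fx=0$ unless $F=F'$. Therefore:
\begin{enumerate}
\item[(i)] $\varepsilon_Fx\neq0$ for only finitely many $F$;
\item[(ii)] if $x\in\gr_kP_J$ and $\varepsilon_Fx\neq0$, then $F\subset W_J$.
\end{enumerate}

We have $g=\sum_{F\subset W_T}\varepsilon_Fg$. By the assumption on $g$, there is $F\subset W_T$, contained neither in $W_{T\setminus t}$ nor in $W_{T\setminus s}$, with $\varepsilon_Fg\neq0$. Choose a linear form $\lambda_0$ with $\lambda_0(\varepsilon_Fg)\neq0$. Let $N$ be the normalizer of $F$ in $W_0$. Since $W_0\cap F=\{1\}$, the group $N$ centralizes $F$, and so acts trivially on the image of $e_F$. Together with (i), this shows that:
\[
\lambda(x)=\sum_{wN\in W_0/N}\lambda_0(\varepsilon_Fw^{-1}x)=\sum_{wN\in W_0/N}\lambda_0(w^{-1}\varepsilon_{wFw^{-1}}x)
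\]
is a well-defined $W_0$-invariant linear form. By Lemma \ref{base}, no $W_0$-conjugate of $F$ lies in $W_{S\setminus t}$ or in $W_{S\setminus s}$. As $W_T$ embeds in $W/W_0$, the only $W_0$-conjugate of $F$ lying in $W_T$ is $F$ itself. We conclude by (ii).
\end{proof}

\begin{proposition}\label{fc}
Condition $(C_k)$ holds for all $k\geq1$. Consequently, the groups $G^{(k)}$ are virtually compact special, and $A$ is residually finite.
\end{proposition}

\begin{proof}
The case $k=1$ is Lemma \ref{base}. Assume $(C_k)$. Let $T$ be spherical, let $s,t\in T$, and let $g\in A_T$ lie outside $A_{T\setminus t}A_{T\setminus s}D_{k+1}(P_T)$. It suffices to find a finite quotient of $G^{(k+1)}$ separating $g$ from $A_{\mathrm{lk}(t)}A_{\mathrm{lk}(s)}$, since there are finitely many cases to consider.

If $g\notin A_{T\setminus t}A_{T\setminus s}D_k(P_T)$, then $(C_k)$ provides one. Otherwise, multiplying on the left by $A_{T\setminus t}$ and on the right by $A_{T\setminus s}$, we may assume that $g\in D_k(P_T)$. Lemma \ref{functional} applies to the class of $g$. We regard the resulting form $\lambda$ as a homomorphism on $D_k(P)$. Its kernel has finitely many conjugates in $A$. Their intersection $\Lambda$ is normal in $A$, contains $D_{k+1}(P)$, and has finite index in $D_k(P)$.

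\medskip
\underline{Step 1}: We show that $g\notin\Lambda A_{S\setminus t}A_{S\setminus s}$.

Suppose that $g\in\Lambda ab$, with $a\in A_{S\setminus t}$ and $b\in A_{S\setminus s}$. Then $ab\in D_k(P)$. By Lemma \ref{cosets} and (\ref{strict}), there is $c\in A_{S\setminus\{s,t\}}$ such that $ac\in D_k(P_{S\setminus t})$ and $c^{-1}b\in D_k(P_{S\setminus s})$. Hence $\lambda(g)=\lambda(ac)+\lambda(c^{-1}b)=0$, a contradiction.

\medskip
\underline{Step 2}: We pass to a finite quotient.

Let $E$ be the image of $A$ in $(A/\Lambda)\times G^{(k)}$. It is a quotient of $G^{(k+1)}$, and it maps onto $G^{(k)}$ with finite kernel. By Lemma \ref{criterion} and Theorem \ref{special}, $G^{(k)}$ is residually finite and good. So $E$ is residually finite, and some finite index subgroup of $E$ embeds in $\Gamma$. Therefore Theorem \ref{special} applies to the action of $E$ on the cube complex of $G^{(k)}$. The images of $A_{\mathrm{lk}(t)}$ and $A_{\mathrm{lk}(s)}$ in $E$ act cocompactly on carriers of hyperplanes, so their product is separable in $E$. By Step 1, it does not contain the image of $g$.
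\end{proof}

\section{Convex sets of chambers in large type}

In Sections 5 and 6, $A$ is of large type. Two distinct walls \textit{cross} if they meet in $U$. Spherical subsets have at most two elements. So two crossing walls are walls of a unique polygon, and the walls through any point of their intersection are the $m\geq3$ walls of this polygon. Their roots form a dihedral root system, and the product $\langle\ ,\ \rangle$ of the two roots of a simple system is $-2\cos(\pi/m)\leq-1$.

\begin{lemma}\label{triangle}
Let $H_1$, $H_2$, $H_3$ be pairwise crossing walls with no common point. Let $\beta_i$ be the root of $H_i$ which is positive on the intersection of the other two walls. Then any two of the $\beta_i$ form a simple system for the corresponding polygon.
\end{lemma}

\begin{proof}
Choose a point in each pairwise intersection. These points span a solid triangle in $U$, on which the walls cut out finitely many segments. Call a triangle bounded by such segments \textit{bad} if some wall passes through one vertex and strictly separates the other two. If $\beta_1,\beta_2$ is not a simple system, then there is a root $a\beta_1-b\beta_2$ with $a,b>0$, and the initial triangle is bad. So it suffices to show that every bad triangle contains a smaller one.

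Let $xyz$ be bad, let $L$ be a wall through $x$ separating $y$ from $z$, and let $H$ be the wall carrying the side $[y,z]$. The walls $L$ and $H$ cross at an interior point $q$ of $[y,z]$. Since $m\geq3$, there is a third wall $L'$ through $q$. Its root is a combination of the roots of $L$ and $H$ with non-zero coefficients. So $L'$ separates $y$ from $z$ and does not contain $x$. Hence $L'$ separates $x$ from $y$ or from $z$, and one of the triangles $xqy$, $xqz$ is bad.
\end{proof}

\begin{corollary}\label{miss}
Let $\beta_1,\beta_2$ be a simple system for a polygon $\Delta$ with $m$ walls, and consider the root $\beta_3=2\cos(\pi/m)\beta_1+\beta_2$ of $\Delta$. Let $H$ be a wall, with root $\beta$, which is not a wall of $\Delta$ and which crosses the walls of $\beta_1$ and $\beta_2$. Then $|\langle\beta,\beta_3\rangle|\geq2$, and this number lies in a finite set depending only on $W$. In particular, no wall crosses all the walls of a polygon.
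\end{corollary}

\begin{proof}
By Lemma \ref{triangle}, the numbers $\langle\beta,\beta_1\rangle$ and $\langle\beta,\beta_2\rangle$ have the same sign, and their absolute values are of the form $2\cos(\pi/m_{st})\geq1$. This gives the first assertion. For the second, note that the roots of crossing walls satisfy $|\langle\beta,\beta_3\rangle|<2$, and that a wall does not cross itself.
\end{proof}

A non-empty subset $\Omega$ of $W$ is \textit{convex} if it is an intersection of half-spaces bounded by walls. We denote by $|\Omega|$ the intersection in $U$ of all the open half-spaces, bounded by walls, that contain the chambers of $\Omega$. This is an open convex set. The walls that meet it are those that separate two elements of $\Omega$, and they form a set $\R_\Omega$. Every finite subset of $W$ lies in a finite convex set, so $P$ is the direct limit of the groups $P(\Omega)$, with $\Omega$ finite, convex and containing $1$.

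\begin{lemma}\label{full}
If $\Omega$ is convex and all the walls of a polygon $\Delta$ lie in $\R_\Omega$, then $\Delta\subset\Omega$.
\end{lemma}

\begin{proof}
Let $x$ be a common point of the walls of $\Delta$. If $x\in|\Omega|$, we are done. Otherwise, some wall $H\notin\R_\Omega$ contains $x$ or separates $x$ from $|\Omega|$. In the first case $H$ is a wall of $\Delta$, contrary to the assumption. In the second case $H$ crosses all the walls of $\Delta$, contrary to Corollary \ref{miss}.
\end{proof}

We recall the structure of $P(\Delta)$ for a polygon $\Delta$ (see \cite{Sa}). It is the fundamental group of the complement of $m$ concurrent lines in $\mathbb{C}^2$. Let $H$ be a wall of $\Delta$, and let $\Delta'$ be one of the two halves into which it cuts $\Delta$. Let $y_1,\dots,y_m$ be the meridians met along a positive path which runs through $\Delta'$ and then crosses $H$. They generate $P(\Delta)$, subject only to the condition that $z_\Delta=y_m\cdots y_1$ is central. Hence:
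\begin{equation}\label{dihedral}
P(\Delta)=P(\Delta')\times\langle z_\Delta\rangle,\qquad P(\Delta')=\ker(\ell_H:P(\Delta)\to\Z).
\end{equation}
The element $z_\Delta$ generates the center. Together with a meridian of $H$, it spans a torus, whose class in $H_2(P(\Delta),\F)$ does not depend on the meridian. We denote this class, and its images, by $[\Delta,H]$. The classes $[\Delta,H]$ span $H_2(P(\Delta),\F)$, and their sum over the walls of $\Delta$ is zero.

\begin{lemma}\label{cut}
Let $\Omega'\subsetneq\Omega$ be finite convex sets. There are convex sets $\Omega^-$ and $\Sigma$, with $\Omega'\cup\Sigma\subset\Omega^-\subsetneq\Omega$, such that $P(\Omega)$ is the pushout of:
\[
P(\Omega^-)\longleftarrow P(\Sigma)\longrightarrow P(\Sigma)\rtimes_\varphi\Z,
\]
where $\varphi$ acts trivially on $H_1(P(\Sigma),\Z)$. Moreover, $H_2(P(\Sigma)\rtimes_\varphi\Z,\F)$ is spanned by classes $[\Delta,H']$ with $\Delta\subset\Omega$.
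\end{lemma}

\begin{proof}
Each wall $H\in\R_\Omega\setminus\R_{\Omega'}$ cuts $\Omega$ into two convex sets, $\Omega^-\supset\Omega'$ and $\Omega^+$. Choose $H$ so that $\Omega^+$ is as small as possible.

\medskip
\underline{Step 1}: We describe $\Omega^+$.

By minimality, a wall that separates $\Omega^+$ also separates $\Omega^-$. So $|\Omega|$ meets the four quadrants defined by this wall and $H$. By convexity, the wall crosses $H$ in $|\Omega|$, and their polygon is contained in $\Omega$. By Corollary \ref{miss}, $\Omega^+$ contains no polygon. Thus no two walls cross in $|\Omega^+|$. It follows that $\Omega^+$ spans a tree in the Cayley graph, with one edge for each wall of $\R_{\Omega^+}$.

The other walls cut the convex set $H\cap|\Omega|$ along pairwise disjoint hyperplanes. The dual graph $\mathcal{T}$ of this subdivision is a tree. Its vertices are the edges of $\Omega$ crossing $H$, and its edges are the polygons of $\Omega$ having $H$ as a wall. Each edge of $\Omega^+$ lies in exactly one of these polygons. So $\Omega^+$ is a subdivision of $\mathcal{T}$, in which each edge of $\mathcal{T}$ is replaced by half of the corresponding polygon. Set $\Sigma=r_H\Omega^+$. This is a convex subset of $\Omega^-$, made of the other halves. (If $\mathcal{T}$ is a point, so are $\Omega^+$ and $\Sigma$.)

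\medskip
\underline{Step 2}: We compute the fundamental group.

Set $\Theta=\Sigma\cup\Omega^+$. Then $X_\Omega=X_{\Omega^-}\cup X_\Theta$ and $X_{\Omega^-}\cap X_\Theta=X_\Sigma$. By van Kampen's theorem, it remains to describe $P(\Theta)$. The complex $X_\Theta$ is a tree of complexes $X_\Delta$, glued along meridian circles of $H$. Consider its infinite cyclic covering defined by $\ell_H$. Each of these circles lifts to a line. By (\ref{dihedral}), each $X_\Delta$ lifts to a connected complex with fundamental group $P(\Delta\cap\Sigma)$, on whose homology the deck group acts trivially. The fundamental group of the covering is the free product of these groups, and so is $P(\Sigma)$. Thus $P(\Sigma)$ maps isomorphically onto the kernel of $\ell_H$ in $P(\Theta)$, and $P(\Theta)=P(\Sigma)\rtimes_\varphi\Z$, with $\varphi$ as required.

The last assertion follows from the Mayer-Vietoris sequence of the tree of groups $P(\Delta)$. Indeed, the homomorphism $\ell_H$ shows that the sum of the groups $H_1$ of the edge groups injects into that of the vertex groups.
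\end{proof}

\begin{proposition}\label{tight}
Let $\Omega'\subset\Omega$ be finite convex sets. Then $P(\Omega')$ embeds in $P(\Omega)$ as a tight subgroup. In particular, $P(\Omega)$ is residually $p$-finite. Moreover, $H_2(P,\F)$ is spanned by the classes $[\Delta,H]$.
\end{proposition}

\begin{proof}
We argue by induction on the cardinality of $\Omega$. We may assume that $\Omega'\neq\Omega$, and apply Lemma \ref{cut}. By the induction hypothesis, $P(\Sigma)$ and $P(\Omega')$ are tight subgroups of $P(\Omega^-)$. So $P(\Omega)$ is an HNN extension of $P(\Omega^-)$, in which $P(\Omega^-)$ is tight by Lemma \ref{hnn}. The first assertion follows by transitivity, and the second by taking a point for $\Omega'$.

Since $H_1(P(\Sigma),\F)$ injects into $H_1(P(\Sigma)\rtimes_\varphi\Z,\F)$, the Mayer-Vietoris sequence shows, by the same induction, that $H_2(P(\Omega),\F)$ is spanned by classes $[\Delta,H]$. Passing to the direct limit gives the last assertion.
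\end{proof}

\section{Proof of the main theorem}

We still assume that $A$ is of large type. In this section, $W_0$ runs over the normal subgroups of finite index in $W$, and $A_0=\theta^{-1}(W_0)$. We need two properties of $W$.

\begin{theorem}\label{coxeter}
The group $W$ is good. If $M_1,\dots,M_r$ are finite index subgroups of stabilizers of walls, then $M_1\cdots M_r$ is separable in $W$.
\end{theorem}

\begin{proof}
All finitely generated Coxeter groups are good \cite{HMV}. The second assertion is a combination of known results. A Coxeter group of large type is hyperbolic relative to its parabolic subgroups of type $(3,3,3)$, which are virtually abelian \cite{Ca}. The stabilizer of a wall is the centralizer of a reflection, so it acts cocompactly on a convex subset of the Davis complex. It is therefore finitely generated and undistorted, hence relatively quasiconvex \cite{Hr}. The action of $W$ on the cube complex dual to its walls is proper \cite{NR}, cosparse \cite{HrW} and virtually special \cite{HW2}. If a virtually sparse special group is hyperbolic relative to virtually abelian subgroups, then its relatively quasiconvex subgroups are separable (\cite{W}, Chapter 15). Finally, Minasyan and Mineh \cite{MM} prove that this implies the separability of all finite products of finitely generated relatively quasiconvex subgroups, provided that finite products of finitely generated subgroups are separable in each peripheral subgroup. This holds in virtually abelian groups, where such a product is a finite union of cosets.
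\end{proof}

(When no triple of generators has labels $(3,3,3)$, the group $W$ is hyperbolic, and the second assertion follows from \cite{HW2} and \cite{M1} alone.)

\medskip

Let $\Rh=\varprojlim\R/W_0$ be the space of \textit{profinite walls}. It has one $\widehat{W}$-orbit for each $W$-orbit in $\R$, and the stabilizer in $\widehat{W}$ of $H\in\R$ is the closure of $\Stab(H)$. The map $H\mapsto r_H$ extends continuously to $\Rh\to\widehat{W}$, so $\R$ embeds in $\Rh$. We define \textit{profinite polygons} in the same way. The walls and polygons of $W$ will be called \textit{discrete}.

The stabilizer in $\widehat{W}$ of a discrete polygon $\Delta$ is a finite subgroup of $W$. The walls of the profinite polygon $g\Delta$ are the $gH$, with $H$ a wall of $\Delta$. A \textit{flag} is a pair $(\Delta,H)$ made of a profinite polygon and one of its walls. Flags form a profinite space. Two distinct profinite walls \textit{cross} if they are walls of a common profinite polygon. Crossing is a closed relation, disjoint from the diagonal.

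\begin{lemma}\label{cycles}
Let $\Delta_0,\dots,\Delta_r$ be profinite polygons, with $\Delta_0=\Delta_r$ discrete, and let $H_i$ be a common wall of $\Delta_{i-1}$ and $\Delta_i$, for $1\leq i\leq r$. For every $W_0$, there is a discrete configuration of the same kind, congruent to the given one modulo $W_0$, and with the same $\Delta_0$, $H_1$ and $H_r$.
\end{lemma}

\begin{proof}
A profinite polygon with a discrete wall $H$ is the image of a discrete polygon with wall $H$ under an element of $\overline{\Stab(H)}$. Starting from $\Delta_0'=\Delta_0$, we thus find discrete polygons $\Delta_i'$, common walls $H_i'$ of $\Delta_{i-1}'$ and $\Delta_i'$, and elements $g_i\in\overline{\Stab(H_i')}$, such that:
\[
H_i=g_1\cdots g_{i-1}H_i',\qquad\Delta_i=g_1\cdots g_i\Delta_i'.
\]
The element $w=g_1\cdots g_r$ maps a discrete polygon to a discrete polygon, so $w\in W$. Let $C_i$ be the set of elements of $\Stab(H_i')$ congruent to $g_i$ modulo $W_0$. Then $w$ lies in the closure of $C_1\cdots C_r$. This set is a translate of a product of finite index subgroups of stabilizers of walls. By Theorem \ref{coxeter}, we have $w=h_1\cdots h_r$ with $h_i\in C_i$. We replace $g_i$ by $h_i$ in the above formulas. This changes neither $H_1=H_1'$ nor $H_r=wH_r'$.
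\end{proof}

\begin{proposition}\label{profinite}
\begin{enumerate}
\item Two distinct profinite walls are walls of at most one profinite polygon.
\item No profinite wall crosses all the walls of a profinite polygon.
\item If $\Omega$ is convex and all the walls of a profinite polygon lie in $\R_\Omega$, then this polygon is discrete and contained in $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\Delta_0$ and $\Delta_1$ share two walls. We may assume that $\Delta_0$ is discrete. By Lemma \ref{cycles} with $r=2$, the polygon $\Delta_1$ is a limit of discrete polygons sharing two walls with $\Delta_0$. These are all equal to $\Delta_0$.

(2) Suppose that $H$ crosses all the walls of $\Delta$, which we may assume to be discrete. Then $H$ is not a wall of $\Delta$. Let $H_1$, $H_2$, $H_3$ be the walls of the roots $\beta_1$, $\beta_2$, $\beta_3$ of Corollary \ref{miss}. By Lemma \ref{cycles} with $r=3$, $H$ is a limit of discrete walls $H'$ which cross $H_1$ and $H_2$ and are not walls of $\Delta$. If $\beta$ is a root of such a wall, then in the geometric representation:
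\[
\mathrm{tr}(r_{H'}r_{H_3})=|S|-4+\langle\beta,\beta_3\rangle^2.
\]
By Corollary \ref{miss}, these traces lie in a finite subset of $\mathcal{O}$, made of real numbers $\geq|S|$. The trace extends continuously to a class function $\widehat{W}\to\varprojlim\mathcal{O}/N\mathcal{O}$, so the trace of $r_Hr_{H_3}$ lies in the same finite set. But $H$ crosses $H_3$, so $r_Hr_{H_3}$ is conjugate in $\widehat{W}$ to the product of the reflections in two crossing discrete walls. Its trace is therefore a real number $<|S|$, a contradiction.

(3) The reflections in two walls of the polygon generate a finite subgroup of $W$. So these two walls cross in $U$, and the polygon is discrete by (1). Now apply Lemma \ref{full}.
\end{proof}

Let $V$ be the space of locally constant functions $\Rh\to\F$. Let $B$ be the space of locally constant functions $b$, from flags to $\F$, such that $\sum_Hb(\Delta,H)=0$ for every profinite polygon $\Delta$. For a vector space $M$, we regard $V\otimes M$ and $B\otimes M$ as spaces of $M$-valued functions. We define $\partial:V\otimes V\otimes M\to B\otimes M$ by:
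\begin{equation}\label{boundary}
\partial f(\Delta,H)=\sum_{H'}\big(f(H,H')-f(H',H)\big),
\end{equation}
where $H'$ runs over the walls of $\Delta$. We set $K_0=\F$, $K_1=V$, and:
\[
K_{n+1}=\ker(\partial:V\otimes K_n\to B\otimes K_{n-1})\qquad(n\geq1).
\]
This makes sense because $K_n\subset V\otimes K_{n-1}$. For $Z\subset\Rh$, a \textit{$Z$-polygon} is a profinite polygon whose walls all lie in $Z$. If $f:Z\to K_n$ is any map, then (\ref{boundary}) defines $\partial f$ on $Z$-polygons, where $f(H,H')$ means $f(H)(H')$.

The next lemma is the main point of this section. It is a Koszul property, and its proof is modelled on the Koszul filtrations of \cite{CTV}.

\begin{lemma}\label{extension}
Let $n\geq1$, let $b\in B\otimes K_{n-1}$, and let $Z\subset\Rh$ be closed. Let $f:Z\to K_n$ be locally constant, with $\partial f=b$ on $Z$-polygons. Then $f$ extends to an element of $V\otimes K_n$ satisfying $\partial f=b$.
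\end{lemma}

\begin{proof}
We argue by induction on $n$. Extend $f$ arbitrarily to a locally constant map on $\Rh$. The profinite polygons on which $\partial f\neq b$ form a compact set, and each of them has a wall outside $Z$. So each has a wall outside one and the same clopen neighbourhood of $Z$. We may therefore assume that $Z$ is clopen. Its complement is a finite disjoint union of clopen sets, none of which contains two crossing walls. It suffices to extend $f$ to $Z\cup O$, for one such set $O$, and to repeat.

A $(Z\cup O)$-polygon $\Delta$ which is not a $Z$-polygon has exactly one wall $H$ in $O$. For another wall $H'$ of $\Delta$, the only unknown term in the equation $\partial f(\Delta,H')=b(\Delta,H')$ is $f(H,H')$. So this equation prescribes a value $h(H,H')\in K_{n-1}$ for $f(H,H')$. The remaining equation, at $(\Delta,H)$, follows from the others, because both sides have sum zero. Let $\mathcal{N}\subset O\times Z$ be the compact set of pairs $(H,H')$ which occur. By Proposition \ref{profinite}(1), such a pair determines $\Delta$, and by compactness it does so continuously. Thus $h$ is well defined and locally constant on $\mathcal{N}$.

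Fix $H\in O$. The set $\mathcal{N}_H=\{H'\mid(H,H')\in\mathcal{N}\}$ is closed, and all its elements cross $H$. By Proposition \ref{profinite}(2), there is no $\mathcal{N}_H$-polygon. So $h(H,\cdot):\mathcal{N}_H\to K_{n-1}$ extends to an element $f_H$ of $K_n$. This is clear if $n=1$, and is the induction hypothesis with $b=0$ if $n\geq2$. The pairs $(L,H')\in\mathcal{N}$ with $f_H(H')\neq h(L,H')$ form a compact set, whose first projection misses $H$. So the value $f(L)=f_H$ is suitable for all $L$ in a clopen neighbourhood of $H$. We conclude by taking a finite clopen partition of $O$ subordinate to these neighbourhoods.
\end{proof}

Let $\Pi$ be the inverse limit, along the inclusions, of the pro-$p$ completions of the groups $A_0$. It is a pro-$p$ group, and there is a natural homomorphism $P\to\Pi$. Our aim is to show that this homomorphism is injective.

\begin{lemma}\label{cohomology}
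Evaluation on the classes $x_H$ and $[\Delta,H]$ gives an isomorphism $H^1(\Pi,\F)\to V$ and an injection $H^2(\Pi,\F)\to B$. Up to sign, the cup product becomes $\partial:V\otimes V\to B$.
\end{lemma}

\begin{proof}
We omit the coefficients $\F$. The Hochschild-Serre spectral sequence gives exact sequences:
\begin{gather*}
0\to H^1(W_0)\to H^1(A_0)\to H^1(P)^{W_0}\to H^2(W_0),\\
H^2(W_0)\to\ker\big(H^2(A_0)\to H^2(P)\big)\to H^1(W_0,H^1(P)).
\end{gather*}
We pass to the direct limit over $W_0$. The terms $H^1(W_0)$ and $H^2(W_0)$ have limit zero, because $W$ is good. The module $H^1(P)$ consists of all functions on $\R$. By Shapiro's Lemma, $H^1(W_0,H^1(P))$ is thus a finite sum of groups $H^1(W_0\cap\Stab(H))$. Its limit is zero as well, since finite index subgroups of $\Stab(H)$ are separable in $W$.

So $\varinjlim H^1(A_0)$ is the space of functions on $\R$ that are invariant under some $W_0$, which is $V$. Also, $\varinjlim H^2(A_0)$ injects into $\bigcup H^2(P)^{W_0}$, which injects into $B$ by Proposition \ref{tight}. Now, the map from a finitely generated group to its pro-$p$ completion induces a bijection on $H^1$ and an injection on $H^2$. Moreover, continuous cohomology turns inverse limits into direct limits (\cite{Se}, I.2.2). This proves the first assertion. The second holds because the homology class of $z_\Delta$ is the sum of the $x_{H'}$ over the walls of $\Delta$.
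\end{proof}

Let $\C$ be the $\Pi$-module of locally constant functions $\Pi\to\F$. For every closed subgroup of $\Pi$, the cohomology of $\C$ vanishes in positive degrees. Set $\C_{-1}=0$, and define $\C_n$ by $\C_n/\C_{n-1}=(\C/\C_{n-1})^\Pi$. Since $\Pi$ is a pro-$p$ group, we have $\C=\bigcup_n\C_n$. We write $Q_n=\C_n/\C_{n-1}$, so that $Q_0=\F$.

For $n\geq0$, the connecting map $\delta:Q_{n+1}\to H^1(\Pi,\C_n)$ is bijective, because $H^1(\Pi,\C)=0$. In particular, $H^1(\Pi,\C_n)\to H^1(\Pi,\C_{n+1})$ is zero. The cohomology sequence of $\C_{n-1}\to\C_n\to Q_n$ therefore reads:
\begin{equation}\label{long}
0\to Q_{n+1}\to V\otimes Q_n\xrightarrow{\ d\ }H^2(\Pi,\C_{n-1})\to H^2(\Pi,\C_n)\to B\otimes Q_n.
\end{equation}
The following lemma is close to results of Positselski and Vishik \cite{PV} and of Labute \cite{La}. We give a direct proof.

\begin{lemma}\label{graded}
For all $n$, the inclusions in (\ref{long}) identify $Q_n$ with $K_n$.
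\end{lemma}

\begin{proof}
We prove by induction on $n\geq1$ that $Q_j=K_j$ for $j\leq n$, and that $H^2(\Pi,\C_{n-1})\to B\otimes K_{n-1}$ is injective. For $n=1$, this is Lemma \ref{cohomology}. Assume that it holds for $n$. The composite of $d$ with this injection is induced by the connecting map of the extension $Q_{n-1}\to\C_n/\C_{n-2}\to Q_n$. That map is the cup product with the class of the extension, and this class is the inclusion $Q_n\to V\otimes Q_{n-1}$. So the composite is $\pm\partial$, and $Q_{n+1}=\ker\partial=K_{n+1}$. By Lemma \ref{extension} with $Z=\emptyset$, the map $\partial$ is onto. Hence $d$ is onto, and the last map in (\ref{long}) is injective.
\end{proof}

\begin{proposition}\label{large}
The homomorphism $P\to\Pi$ is injective.
\end{proposition}

\begin{proof}
Let $\Omega$ be a finite convex set containing $1$, and let $\Pi_\Omega$ be the pro-$p$ completion of $P(\Omega)$. By Proposition \ref{tight}, $P(\Omega)$ embeds in $\Pi_\Omega$. So it suffices to show that $\Pi_\Omega\to\Pi$ is injective. The classes $x_H$, with $H\in\R_\Omega$, form a basis of $H_1(P(\Omega),\Z)$, since each application of Lemma \ref{cut} adds one wall and one meridian. Thus $H^1(\Pi_\Omega,\F)$ is the space of functions on $\R_\Omega$, and $V$ maps to it by restriction.

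\medskip
\underline{Step 1}: We show that $H^1(\Pi_\Omega,\C)=0$.

Let $c\in H^1(\Pi_\Omega,\C_n)$. By Lemma \ref{graded}, its image in $H^1(\Pi_\Omega,Q_n)$ is a map $f:\R_\Omega\to K_n$. We claim that $f$ extends to an element $\tilde f$ of $K_{n+1}$. This is clear if $n=0$. If $n\geq1$, then $f$ is killed by the connecting map to $H^2(\Pi_\Omega,Q_{n-1})$. Evaluating on the classes $[\Delta,H]$, we see that $\partial f=0$ on the polygons contained in $\Omega$. By Proposition \ref{profinite}(3), these are all the $\R_\Omega$-polygons. So Lemma \ref{extension}, with $b=0$, proves the claim.

The class $\delta(\tilde f)$ dies in $H^1(\Pi,\C)$. Its restriction to $\Pi_\Omega$ differs from $c$ by a class coming from $H^1(\Pi_\Omega,\C_{n-1})$. By induction on $n$, the class $c$ dies in $H^1(\Pi_\Omega,\C)$.

\medskip
\underline{Step 2}: We show that the kernel $N$ of $\Pi_\Omega\to\Pi$ is trivial.

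Consider the inflation-restriction sequence:
\[
H^1(\Pi_\Omega,\C)\to H^1(N,\C)^{\Pi_\Omega/N}\to H^2(\Pi_\Omega/N,\C).
\]
The left term is zero by Step 1. The right term is zero because $\Pi_\Omega/N$ is a closed subgroup of $\Pi$. A pro-$p$ group has non-zero invariants in any non-zero discrete $\F$-module, so $H^1(N,\C)=0$. As $N$ acts trivially on $\C$, we get $H^1(N,\F)=0$, and so $N=\{1\}$.
\end{proof}

\begin{theorem}\label{main}
Every Artin group of large type, and every Artin group of type FC, is residually finite.
\end{theorem}

\begin{proof}
Type FC is covered by Proposition \ref{fc}. Let $A$ be of large type, and let $g\in A\setminus\{1\}$. If $g\notin P$, then $g$ survives in the residually finite group $W$. If $g\in P$, then by Proposition \ref{large} it survives in a finite $p$-quotient of some $A_0$. In both cases, $g$ lies outside a subgroup of finite index in $A$.
\end{proof}

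\section{Applications}

A finitely generated residually finite group is Hopfian, by a theorem of Mal'cev, and has a residually finite automorphism group, by a theorem of Baumslag (see \cite{LS}, IV.4). So Theorem \ref{main} gives:

\begin{corollary}\label{hopf}
An Artin group of large type or of type FC is Hopfian, and its automorphism group is residually finite.
\end{corollary}

For the pure Artin group, the two classes can be mixed. The \textit{irreducible components} of $T\subset S$ are the connected components of the graph on $T$ in which $s$ and $t$ are joined when $m_{st}\geq3$.

\begin{theorem}\label{pure}
Suppose that every irreducible component of every clique is spherical or of large type. Then $P$ is residually $p$-finite for every prime $p$.
\end{theorem}

\begin{proof}
The pure Artin group of a clique is the direct product of the pure Artin groups of its irreducible components. Each factor is residually $p$-finite, by Theorem \ref{marin} or by Proposition \ref{large}. We conclude by Proposition \ref{cliques}.
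\end{proof}

A group is \textit{bi-orderable} if it has a total order invariant under left and right multiplication. It is \textit{locally indicable} if every non-trivial finitely generated subgroup maps onto $\Z$. Bi-orderable groups are locally indicable, locally indicable groups are left-orderable, and local indicability is preserved by extensions.

\begin{corollary}\label{order}
Under the assumption of Theorem \ref{pure}, $P$ is bi-orderable, and $A$ has a locally indicable, hence left-orderable, subgroup of finite index.
\end{corollary}

\begin{proof}
By a theorem of Rhemtulla \cite{Rh}, a group which is residually $p$-finite for infinitely many primes $p$ is bi-orderable. This applies to $P$. By \cite{HW2}, some finite index subgroup $W_0$ of $W$ embeds in a right-angled Artin group, which is bi-orderable by \cite{DK}. Then $\theta^{-1}(W_0)$ is an extension of locally indicable groups.
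\end{proof}

\end{document}
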